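\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\avg}[1]{\langle #1\rangle}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\mi}{\mathcal{I}}

\begin{document}
\title{Planar spin glasses do not break replica symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that Ising spin glasses on planar graphs of bounded degree have no replica symmetry breaking. At every positive temperature, and for every nondegenerate law of the i.i.d.\ couplings, the bond overlap concentrates under the Gibbs measure. For Gaussian couplings this gives the extended Ghirlanda--Guerra identities without perturbation or averaging. On the square lattice with symmetric couplings, including the $\pm J$ model, we also show that the overlap has a deterministic limit and that all even correlations have a thermodynamic limit.
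\end{abstract}
\maketitle

\section{Introduction}
Let $G_N=(V_N,E_N)$ be a simple graph with $N$ vertices, none of them isolated. Let $(J_e)_{e\in E_N}$ be i.i.d.\ real random variables, and fix $\beta\in(0,\infty)$. For $\sigma\in\{-1,1\}^{V_N}$ and $e=\{i,j\}$, write $\sigma_e=\sigma_i\sigma_j$. The Ising spin glass on $G_N$ is the Gibbs measure that gives $\sigma$ mass proportional to
\[
\exp\biggl(\beta\sum_{e\in E_N}J_e\sigma_e\biggr).
\]
When $G_N$ is a box in $\zz^d$, this is the Edwards--Anderson model \cite{EA}. Let $\sigma^1,\sigma^2,\ldots$ be independent samples (replicas) from the Gibbs measure, let $\avg{\cdot}$ be the average over them, and put $\nu(\cdot)=\ee\avg{\cdot}$. The bond overlap of two replicas is
\[
R_{\ell,\ell'}:=\frac1{|E_N|}\sum_{e\in E_N}\sigma_e^\ell\sigma_e^{\ell'}.
\]
Replica symmetry is broken if $R_{1,2}$ keeps fluctuating under the Gibbs measure as $N\to\infty$. The basic constraints on such fluctuations are the identities of Ghirlanda and Guerra \cite{GG}. In extended form they say that for every continuous $\phi$ and every bounded measurable function $f$ of the overlaps among the first $n$ replicas,
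\begin{equation}\label{gg}
\nu(\phi(R_{1,n+1})f)-\frac1n\nu(\phi(R_{1,2}))\nu(f)-\frac1n\sum_{\ell=2}^n\nu(\phi(R_{1,\ell})f)\to0.
\end{equation}

For Gaussian couplings and linear $\phi$, Chatterjee \cite{C09} proved \eqref{gg} wherever the limiting free energy is differentiable. He left the case of general $\phi$ open. That case implies ultrametricity \cite{P13}, and it has since been obtained for mean field models: by Panchenko \cite{P10} for generic mixtures, and recently by Aronow and Lopatto \cite{AL26} for mixed even $p$-spin models.

Much less is known at short range. Chatterjee \cite{C15} ruled out replica symmetry breaking in the random field Ising model, using the FKG inequality. Frustrated models have no such inequality, and work on them has centered on two dimensions. Newman and Stein \cite{NS01} showed that two ground states drawn from metastates on $\zz^2$ differ by at most one domain wall, and the half-plane was settled in \cite{ADNS}. A second line of work \cite{ANSW,NS23,NS24,NS25} gives lower bounds of volume order on the variance of the energy or free energy difference between two states. In two dimensions these can be played against an upper bound of surface order. This line of work concerns continuously distributed couplings on $\zz^d$.

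Our main result needs neither a lattice nor any regularity of the disorder. We allow $o(N)$ of the spins to be fixed, in a way that does not depend on the couplings.

\begin{thm}\label{main}
Suppose that the graphs $G_N$ have bounded degrees and become planar after the deletion of $o(N)$ vertices. Suppose that the law of $J_e$ is not a point mass. Then for every $\beta\in(0,\infty)$,
\[
\lim_{N\to\infty}\nu\bigl((R_{1,2}-\avg{R_{1,2}})^2\bigr)=0.
\]
\end{thm}

The theorem includes boxes in any planar lattice, with free, periodic or fixed boundary conditions. The couplings need not be symmetric and need not have any moments. For instance, it covers the whole positive temperature phase diagram of the two-dimensional $\pm J$ model with any bias, including the phase boundaries. It also answers the question of \cite{C09} for planar graphs, under the hypothesis used there for linear $\phi$.

\begin{cor}\label{cor}
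In the setting of Theorem \ref{main}, let $\beta J_e=a+sg_e$ with $g_e$ standard Gaussian. Suppose that the mean free energy per spin converges to a function $p(s)$. If $p$ is differentiable at $s\ne0$, then $\nu((R_{1,2}-\nu(R_{1,2}))^2)\to0$, and \eqref{gg} holds for all $n$, $f$ and $\phi$.
\end{cor}

Theorem \ref{main} leaves open the possibility that $\avg{R_{1,2}}$ fluctuates with the disorder, or that the state depends chaotically on the volume. For symmetric couplings on the square lattice we exclude both. Write $\sigma_A=\prod_{i\in A}\sigma_i$.

\begin{thm}\label{square}
Let $G_N$ be square boxes in $\zz^2$ centered at the origin. Let the law of $J_e$ be symmetric, with $0<\ee J_e^2<\infty$, and let $\beta\in(0,\infty)$.
\begin{enumerate}
\item With periodic boundary conditions, $\avg{\sigma_A}$ converges in probability for every finite set $A$ of even cardinality.
\item There is a constant $q(\beta)$ such that $\nu((R_{1,2}-q(\beta))^2)\to0$ for free, periodic and fixed boundary conditions. In particular \eqref{gg} holds at every positive temperature.
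\end{enumerate}
\end{thm}

For continuous couplings, Theorem \ref{square} overlaps with the program of \cite{ANSW,NS23,NS24}, on which we do not rely. We know of no earlier result of this kind for the $\pm J$ model.

These results have limits. They concern bond variables, so they do not decide whether a planar model can have two pure states related by a global spin flip. They give no rate, and they say nothing about zero temperature, external fields or dimension three.

Both proofs start from the positive temperature analogue of the theorem of \cite{NS01}: two replicas differ by at most one infinite wall. For Theorem \ref{main} we deduce that \emph{linear combinations} of pure states are still free fermion states. The pure states then form too small a family to respond to the disorder as a nontrivial mixture must. This last step is close in spirit to the result of Arguin and Chatterjee \cite{AC} that nontrivial stochastically stable structures are infinite dimensional. For Theorem \ref{square} we show that reversing the couplings along half of the wall is a nonsingular operation. This makes a free energy measured along the wall behave like a random walk, and a random walk fluctuates too much.

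\section{Proof}
\subsection{Passing to infinite volume}
It suffices to prove Theorem \ref{main} along a subsequence of any given subsequence. Once the exceptional vertices are deleted, $G_N$ is a subgraph of a triangulation of the sphere with bounded degrees and $O(N)$ vertices (see \cite{BS}). Call the edges of $G_N$ \emph{real}, and give all other edges coupling zero. Root the triangulation at a uniformly chosen edge. Mark it with the couplings and with the marginals of the Gibbs measure on finite sets.

Along a subsequence, these objects converge locally in law to a triple $(T,J,\Gamma)$. Here $T$ is an infinite triangulation and $\Gamma$ is a Gibbs measure on $T$ for the couplings $J$. The triple is unimodular, that is, it obeys the mass transport principle \cite{AL07}. This is the metastate construction of Aizenman and Wehr \cite{AW}.

For a measure $\alpha$ and a finite set $K$ of edges, let $\alpha^K$ be the probability measure proportional to $\exp(-\beta\sum_{e\in K}J_e\sigma_e)\,\alpha$. The following property holds in finite volume for sets $K$ of real edges, and passes to the limit:
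\begin{equation}\label{cavity}
\text{given $T$, the couplings $J_K$ are i.i.d.\ and independent of $(J_{K^c},\Gamma^K)$.}
\end{equation}
We use standard facts about Gibbs measures \cite[Chapter 7]{Ge}. There is a decomposition $\Gamma=\int\alpha\,w(d\alpha)$ into pure states. In a pure state, the conditional mean of a local function given the spins outside a growing ball converges to its mean. The pure states of $\Gamma^K$ are the measures $\alpha^K$, with weights $w^K$ whose density with respect to $w$ lies between $\exp(\pm2\beta\sum_K|J_e|)$.

\begin{prop}\label{pure}
Almost surely, $\alpha(\sigma_e)=\Gamma(\sigma_e)$ for $w$-almost every $\alpha$ and every real edge $e$.
\end{prop}

Theorem \ref{main} follows from this. Indeed,
\[
\avg{(R_{1,2}-\avg{R_{1,2}})^2}\le\frac2{|E_N|^2}\sum_{e,e'}|\avg{\sigma_e\sigma_{e'}}-\avg{\sigma_e}\avg{\sigma_{e'}}|.
\]
If $e'$ lies outside the ball of radius $r$ around $e$, the summand is at most the Gibbs average of $|\avg{\sigma_e\mid\text{spins outside the ball}}-\avg{\sigma_e}|$. The expectation of this local quantity, averaged over $e$, converges to its analogue for $\Gamma$. By Proposition \ref{pure}, that analogue tends to zero as $r\to\infty$.

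Corollary \ref{cor} then follows as in \cite{C15}. Theorem 2 of \cite{C09} gives \eqref{gg} for linear $\phi$. With $n=2$ and $f=R_{1,2}$ it reads
\[
2\nu(R_{1,2}R_{1,3})-\nu(R_{1,2})^2-\nu(R_{1,2}^2)\to0.
\]
By Theorem \ref{main}, $\nu(R_{1,2}R_{1,3})-\nu(R_{1,2}^2)\to0$. So the variance of $R_{1,2}$ under $\nu$ tends to zero, and this implies \eqref{gg}.

\subsection{There is at most one infinite wall}
By the planar separator theorem \cite{LT}, for each $\varepsilon>0$ one can delete a fraction $\varepsilon$ of the edges of our finite triangulations so that the remaining components have bounded size. Hence $T$ is amenable in the sense of \cite[Section 8]{AL07}. The Burton--Keane count of trifurcations \cite{BK} therefore applies, and gives:
\begin{equation}\label{ends}
\text{every component of a unimodular subgraph of $T$ has at most two ends.}
\end{equation}

In particular $T$ has one or two ends. Suppose that it has two. By mass transport, there is a random $M<\infty$ such that cuts between the ends with $\sum|J_e|\le M$ occur infinitely often in both directions. Any two Gibbs measures then have a bounded density with respect to each other. So there is only one Gibbs measure, and Proposition \ref{pure} holds. From now on $T$ has one end, and is thus a triangulation of the plane.

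Let $q$ assign signs to the vertices of $T$. Each triangle has zero or two sides with $q_e=-1$. The dual edges crossing these sides therefore form disjoint loops and doubly infinite paths, which we call \emph{walls}.

\begin{lem}\label{onewall}
Suppose that $q$ is unimodular, and that every configuration on a finite set has positive conditional probability given the rest. Then almost surely $q$ has at most one infinite wall.
\end{lem}
\begin{proof}
Two infinite walls would separate three infinite clusters of constant sign. So it suffices to show that the number $n_+$ of infinite plus clusters is at most one, the minus clusters being treated in the same way. If $n_+\ge3$, setting $q=1$ on a large ball creates a cluster with three ends, contrary to \eqref{ends}. If $n_+=2$, the same operation reduces $n_+$ to one.

But such an operation almost surely leaves $n_+$ unchanged. To see this, approximate $n_+$ in $L^1$ by a local function, and average that function along a symmetric random walk on the edges of $T$. By the ergodic theorem the limit is close to $n_+$ in $L^1$. The limit is not affected by a finite change of $q$, because the walk spends a vanishing fraction of its time near any finite set. Since the changed field has a law absolutely continuous with respect to the original, the claim follows.
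\end{proof}

The lemma applies to $q=\sigma\tau$, where $\sigma$ and $\tau$ are drawn independently from two independent pure states, or from the same pure state.

\subsection{Pure states span few dimensions}
A \emph{matchgate} is a planar graph with complex edge weights and with terminals $1,\ldots,m$ in cyclic order on its outer face. Its \emph{signature} $\psi(S)$ is the weighted number of perfect matchings that remain when the terminals in $S$ are removed. Cai and Gorenstein \cite{CG} proved that a function $\psi$ on subsets of $\{1,\ldots,m\}$ is a signature if and only if, whenever $S\sd S'=\{p_1<\cdots<p_l\}$,
\begin{equation}\label{mgi}
\sum_{i=1}^l(-1)^i\psi(S\sd p_i)\,\psi(S'\sd p_i)=0.
\end{equation}

\begin{lem}\label{rank}
Let $\alpha_1,\ldots,\alpha_n$ be independent samples from $w$. Almost surely, for all finite nonempty sets of edges $K_0\subseteq K$, the laws of $(\sigma_e)_{e\in K_0}$ under $\alpha_1^K,\ldots,\alpha_n^K$ span a linear space of dimension at most $2|K_0|^2$.
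\end{lem}
\begin{proof}
Choose a subcomplex $B$ of $T$ that is a closed disc with $K$ in its interior, and number its boundary edges cyclically. Given a pure state $\alpha$, remove all the couplings in $B$. Let $\psi_\alpha(S)$ be the resulting probability that $S$ is the set of boundary edges with $\sigma_e=1$. We claim that for any $\alpha,\alpha'$ among $\alpha_1,\ldots,\alpha_n$,
\begin{equation}\label{polar}
\sum_{i=1}^l(-1)^i\bigl[\psi_\alpha(S\sd p_i)\psi_{\alpha'}(S'\sd p_i)+\psi_\alpha(S'\sd p_i)\psi_{\alpha'}(S\sd p_i)\bigr]=0.
\end{equation}

Draw $\sigma$ and $\tau$ independently from $\alpha$ and $\alpha'$, with the couplings in $B$ removed. The two products in the $i$th bracket are the probabilities of two events $\mathcal A_i$ and $\mathcal B_i$. On each of these events, the walls of $\sigma\tau$ cross the boundary of $B$ exactly at $p_1,\ldots,p_l$. Follow them outward. They form finite arcs joining pairs of these edges, and infinite arms. By Lemma \ref{onewall} and parity, there are zero or two arms.

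Given a finite arc, close it up through the interior of $B$, and flip both $\sigma$ and $\tau$ on the finite set of enclosed vertices. This fixes $\sigma\tau$. Outside the interior of $B$, its effect is to exchange $\sigma_e$ and $\tau_e$ along the arc. It preserves the total energy and hence, by the DLR equations, the measure.

If the arc joins $p_i$ to $p_j$, this exchange maps $\mathcal A_i$ to $\mathcal A_j$ and $\mathcal B_i$ to $\mathcal B_j$. If the arms start at $p_i$ and $p_j$, exchanging along \emph{all} the finite arcs maps $\mathcal A_i$ to $\mathcal B_j$. In both cases the crossings on one side of the pair $p_i,p_j$ are joined among themselves, by planarity. Hence $i-j$ is odd. All contributions to \eqref{polar} thus cancel in pairs, which proves the claim.

By \eqref{polar}, every complex linear combination $\psi$ of $\psi_{\alpha_1},\ldots,\psi_{\alpha_n}$ satisfies \eqref{mgi}. So $\psi$ is the signature of a matchgate, which we draw outside $B$. Inside $B$ we use Fisher's construction \cite{F}. Replace each triangle by a $3$-cycle with unit weights, having one node for each side. Across each edge $e$, join the two nodes, or the node and the terminal, by an edge of weight $y_e$. Perfect matchings then correspond to configurations of bond variables on $B$, the edge across $e$ being used when $\sigma_e=1$.

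Set $y_e=e^{2\beta J_e}$ off $K$ and $y_e=1$ on $K\setminus K_0$. Let $P_\psi(y)$ be the weighted number of perfect matchings of the whole graph, as a polynomial in $(y_e)_{e\in K_0}$. It is linear in $\psi$. For $\psi=\psi_\alpha$ it is a positive multiple of the generating function of $(\sigma_e)_{e\in K_0}$ under $\alpha^K$.

The whole graph is planar, so $P_\psi$ is the Pfaffian of a signed adjacency matrix \cite{K}. If $P_\psi(\mathbf 1)\ne0$, expanding this Pfaffian at $y=\mathbf 1$ gives
\[
P_\psi(y)=P_\psi(\mathbf 1)\sum_{I\subseteq K_0}\operatorname{Pf}(H_I)\prod_{e\in I}(y_e-1).
\]
Here $H$ is an antisymmetric matrix indexed by the $2|K_0|$ nodes at the variable edges, and $H_I$ is its restriction to the nodes of $I$. Thus a nonempty open subset of the linear space $\{P_\psi\}$ lies in the image of a polynomial map in $1+|K_0|(2|K_0|-1)\le2|K_0|^2$ variables. This bounds its dimension.
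\end{proof}

\subsection{Proof of Proposition \ref{pure}}
Condition the root $e$ to be real. Let $b_e(\alpha)=\alpha^{\{e\}}(\sigma_e)$ and $g(x)=\tanh\beta x-\ee\tanh\beta J_e$, and define
\[
c:=\ee\Bigl[g(J_e)\int b_e(\alpha)\,w(d\alpha)\Bigr].
\]
Let $m_1$ and $m_2$ be the first two moments of $b_e$ under $w^{\{e\}}$, and let $t=\tanh\beta J_e$. The integral above equals $(m_1+tm_2)/(1+tm_1)$, whose derivative in $t$ is $(m_2-m_1^2)/(1+tm_1)^2$. By \eqref{cavity}, $t$ is independent of $(m_1,m_2)$, and it is not constant. Hence $c\ge0$, with equality only if $b_e$ is $w$-almost surely constant. Since $\alpha(\sigma_e)=(b_e+t)/(1+tb_e)$, it is enough to show that $c=0$.

Run a lazy symmetric random walk on the edges of $T$, observed only on real edges. Let $K=\{e_1,\ldots,e_k\}$ be its positions at times $m,2m,\ldots,km$. The picture seen from each $e_i$ has the same law as the picture seen from the root. As $m\to\infty$, the distances between these edges tend to infinity in probability. Under a pure state $\alpha$ drawn from $w$, the variables $\sigma_{e_i}$ therefore become independent. So the law of $(\sigma_{e_i})_{i\le k}$ under $\alpha^K$ approaches, in probability, the product measure with means $b_{e_i}(\alpha)$. The same is true when $\alpha$ is drawn from $w^K$.

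Let $b=(\alpha^K(\sigma_{e_i}))_{i\le k}$ with $\alpha$ drawn from $w$, and let $\mu$ be the law of this vector under $w^K$. Take a subsequential limit in law of $(J_K,\mu,b)$ as $m\to\infty$. The limit has the following properties.
\begin{enumerate}
\item The couplings $J_1,\ldots,J_k$ are i.i.d.\ and independent of $\mu$, by \eqref{cavity}.
\item $\ee[g(J_i)b_i]=c$ for each $i$.
\item $b\in\operatorname{supp}\mu$ almost surely, by the bound on the density of $w^K$.
\item For any $k_0$ of the coordinates, the product measures with mean vectors in $\operatorname{supp}\mu$ span at most $2k_0^2$ dimensions. This follows from Lemma \ref{rank}, since an upper bound on rank is a closed condition.
\end{enumerate}

We now bound the size of $\operatorname{supp}\mu$ by sampling coordinates, as in Dudley's entropy bound \cite{D}. Fix $\delta\in(0,1)$, choose $k_0$ with $2k_0^2(1-\delta^2/4)^{k_0}\le1/2$, and let $k\ge k_0$. Suppose that $b^1,\ldots,b^n\in\operatorname{supp}\mu$ satisfy $k^{-1}|b^j-b^{j'}|^2>\delta^2$ for $j\ne j'$. Let $K_0$ be a uniformly random set of $k_0$ coordinates, and put
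\[
v^j:=\bigotimes_{i\in K_0}\frac{(1,b^j_i)}{\sqrt{1+(b_i^j)^2}}.
\]
These unit vectors are multiples of the vectors of moments of the product measures. So their Gram matrix has rank at most $2k_0^2$, and it has trace $n$. Also
\[
(v^j\cdot v^{j'})^2\le\prod_{i\in K_0}\bigl(1-\tfrac14(b_i^j-b_i^{j'})^2\bigr).
\]
For $j\neq j'$, the mean of this product is at most $(1-\delta^2/4)^{k_0}$, by Maclaurin's inequality. The squared trace of a symmetric matrix is at most its rank times the sum of its squared entries. Hence
\[
n^2\le2k_0^2\bigl(n+n^2(1-\delta^2/4)^{k_0}\bigr),
\]
and so $n\le4k_0^2$.

Thus $\operatorname{supp}\mu$ is covered by $4k_0^2$ balls of radius $\delta\sqrt k$, whose centers are independent of $J_1,\ldots,J_k$. Consequently
\[
c\le\ee\sup_{b\in\operatorname{supp}\mu}\frac1k\sum_{i=1}^kg(J_i)b_i\le2\delta+\frac{4k_0^2}{\sqrt k}.
\]
Let $k\to\infty$ and then $\delta\to0$ to get $c=0$. This proves Proposition \ref{pure}, and with it Theorem \ref{main} and Corollary \ref{cor}.

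\subsection{The square lattice}
We turn to Theorem \ref{square}. Take $T$ to be $\zz^2$ with the same diagonal added to every square. The limits $(J,\Gamma)$ are now translation invariant. Let $\Gamma^1$ and $\Gamma^2$ be two such limits, possibly from different boundary conditions and subsequences. Couple them so that they are independent given $J$. Then \eqref{cavity} holds for the pair.

\begin{prop}\label{unique}
Almost surely, $\Gamma^1(\sigma_e)=\Gamma^2(\sigma_e)$ for every edge $e$ of $\zz^2$.
\end{prop}

Both propositions extend from single bonds to all even correlations. Indeed, let $\alpha,\alpha'$ be two independent samples from $w$, or else $\Gamma^1,\Gamma^2$. Replace the couplings on a finite set $K$ by independent copies $J'_K$, and reweight. By \eqref{cavity} the new law is equivalent to the old one, so the bond means agree for almost every $J'_K$. The two polynomials
\[
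\alpha^K\Bigl(\prod_{e\in K}(1+t_e\sigma_e)\Bigr),\qquad\alpha'^K\Bigl(\prod_{e\in K}(1+t_e\sigma_e)\Bigr),\qquad t_e=\tanh\beta J_e',
\]
therefore change by the same factor when one coupling is changed. So their ratio is almost everywhere constant. They are affine in each $t_e$, they have constant term one, and no $t_e$ is almost surely constant. Hence they are equal. In particular, Proposition \ref{pure} shows that each $\Gamma^i$ is a mixture of one pure state and its global flip.

Given Proposition \ref{unique}, conditional independence shows that for $|A|$ even, every limit gives $\sigma_A$ the same mean $m_A(J)$. On the torus the root may be fixed. So $(J,\avg{\sigma_A})$ converges in law to $(J,m_A(J))$, which is convergence in probability. For the other boundary conditions, the same reasoning with a random root gives $|E_N|^{-1}\sum_e\ee|\avg{\sigma_e}-m_e(J)|\to0$. By the ergodic theorem, $\avg{R_{1,2}}=|E_N|^{-1}\sum_e\avg{\sigma_e}^2$ converges to a constant. Together with Theorem \ref{main}, this proves Theorem \ref{square}.

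To prove Proposition \ref{unique}, draw $\sigma$ from $\Gamma^1$ and $\tau$ from $\Gamma^2$, and let $q=\sigma\tau$. Let $\gamma$ be the infinite wall of $q$, when there is one, oriented with $q=1$ on its left. We identify a dual path with the set of edges that it crosses. Put $\xi_e=J_e\sigma_e$ and $\omega=(\xi,q)$. Let $\xi^A$ denote $\xi$ with the signs reversed on $A$.

Exchanging $\sigma_e$ and $\tau_e$ along a finite wall preserves $\Gamma^1\otimes\Gamma^2$. Doing this for all finite walls in a growing box shows that $\xi^\gamma$ has the same conditional law as $(J_e\tau_e)$, given $(J,\Gamma^1,\Gamma^2)$. In the same way,
\[
\Gamma^1(\sigma_e)-\Gamma^2(\sigma_e)=2\,\ee[\sigma_e1_{\{e\in\gamma\}}\mid J,\Gamma^1,\Gamma^2].
\]
Assume that Proposition \ref{unique} fails. Then, with positive probability, $\gamma$ crosses an edge of $\zz^2$ at which $\Delta_e:=\sigma_e(\Gamma^1(\sigma_e)-\Gamma^2(\sigma_e))$ is nonzero. We will derive a contradiction.

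For a finite set $A$ of edges of $T$, let $\partial A$ be the set of triangles with an odd number of sides in $A$. For a box $B$ define
\[
Z_B(\xi;S):=\sum_{A:\,\partial A=S}\exp\Bigl(-2\beta\sum_{e\in A}\xi_e\Bigr),
\]
where $A$ runs over sets of interior edges of $B$. Let $Z(\xi;S)$ be the limit of $Z_B(\xi;S)/Z_B(\xi;\emptyset)$ as $B\uparrow\zz^2$. Let $u_e(\xi)$ be the limiting mean of $(-1)^{1_{\{e\in A\}}}$ when $A$ is drawn with these weights and $S=\emptyset$. The quantities before the limit are conditional expectations given the spins outside the interior of $B$. So the limits exist, and
\begin{equation}\label{zdef}
Z(\xi;\partial A)=\Gamma^1\bigl(e^{-2\beta\sum_AJ_e\sigma_e}\bigr),\qquad Z(\xi^A;S)=\frac{Z(\xi;S\sd\partial A)}{Z(\xi;\partial A)}.
\end{equation}
Moreover $u_e(\xi)=\sigma_e\Gamma^1(\sigma_e)$, and $\Delta_e=u_e(\xi)+u_e(\xi^\gamma)$ for $e\in\gamma$. Moving a point of $S$ across an edge $e$ changes $\log Z$ by at most $2\beta|\xi_e|$.

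We need an inequality of the type of Simon and Lieb \cite{S,L}. If $\partial A=\{x,z\}$, $e\in A$, and $y$ is a triangle with side $e$, then
\begin{equation}\label{simon}
\tfrac12|u_e(\xi)+u_e(\xi^A)|\,Z(\xi;x,z)\le Z(\xi;x,y)\,Z(\xi;y,z).
\end{equation}
To prove it, work in $B$ and draw $C$ and $D$ independently with the above weights, with $\partial C=\emptyset$ and $\partial D=\{x,z\}$. The first factor in \eqref{simon} is $|\pp(e\in D)-\pp(e\in C)|$. Exchanging $C$ and $D$ on a component of $C\sd D$ that avoids $x$ preserves the weights. So this factor is at most the probability that $y$ is joined to $x$ in $C\sd D$. On that event, exchange $C$ and $D$ along a path from $x$ to $y$ determined by $C\sd D$. This is a weight-preserving injection into pairs with boundaries $\{x,y\}$ and $\{y,z\}$. Now let $B\uparrow\zz^2$.

\subsection{Reversing the couplings along the wall}
Identify $\zz^2$ with the set of lower triangles. The wall alternates between lower and upper triangles. Let $\pp_0$ be the law of $\omega$ conditioned on $0\in\gamma$. Let $(\gamma_t)_{t\in\zz}$ be the successive lower triangles on $\gamma$, with $\gamma_0=0$. Let $\theta$ translate $\gamma_1$ to the origin. By mass transport, $\theta$ preserves $\pp_0$. Let $\mi$ be its invariant $\sigma$-field. Let $\Phi_t$ reverse $\xi$ on the part of $\gamma$ after $\gamma_t$, leaving $q$ unchanged.

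\begin{lem}\label{flip}
The image of $\pp_0$ under $\Phi_0$ is absolutely continuous with respect to $\pp_0$. The same holds for reversal before $\gamma_0$, and hence for $\xi\mapsto\xi^\gamma$.
\end{lem}
\begin{proof}
For $x,y\in\zz^2$, take a dual path $\pi$ from $x$ to $y$ and put
\[
\Theta(x,y):=\Gamma^1\bigl(e^{-2\beta\sum_\pi J_e\sigma_e}\bigr)\,\Gamma^2\bigl(e^{-2\beta\sum_\pi J_e\sigma_e}\bigr).
\]
Reverse the couplings on $\pi$ and reweight $\Gamma^1$ and $\Gamma^2$. By \eqref{cavity} and symmetry, this preserves the law of $(J,\Gamma^1,\Gamma^2)$, and it turns $\Theta$ into $1/\Theta$. The event $\mathcal E$ that $\gamma$ exists is a tail event, invariant under global flips. It is therefore determined by $(J,\Gamma^1,\Gamma^2)$, and it is unaffected by the reversal.

On the event $\{x,y\in\gamma\}$, let $I$ be the part of $\gamma$ between $x$ and $y$. Flip both $\sigma$ and $\tau$ at the vertices enclosed by $\pi\sd I$. This fixes $q$. Combined with the reversal on $\pi$, it turns $\xi$ into $\xi^I$. It also preserves the total energy, because $\sigma_e+\tau_e=0$ on $I$. So on this event it maps $\Gamma^1\otimes\Gamma^2$ to $\Theta$ times the reweighted measure. Hence $\pp(x,y\in\gamma\mid J,\Gamma^1,\Gamma^2)\le\Theta(x,y)$, and for $G\ge0$,
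\begin{equation}\label{swap}
\ee[G(\xi^I,q);\,x,y\in\gamma]=\ee[G(\xi,q)/\Theta(x,y);\,x,y\in\gamma].
\end{equation}

The first fact gives $\pp(x,y\in\gamma,\ \Theta(x,y)<\delta)\le\delta$. On $\mathcal E$, the distances from $x$ and $y$ to $\gamma$ are tight, uniformly in $x$ and $y$. Moving $x$ or $y$ a bounded distance changes $\log\Theta$ by a tight amount. So on $\mathcal E$, $\log\Theta(x,y)$ is bounded below in probability, uniformly in $x$ and $y$. By symmetry it is tight. The same change of variables gives
\[
\ee[\Theta^{-1};\,x,y\in\gamma,\ \Theta<\delta]=\pp(x,y\in\gamma,\ \Theta>1/\delta).
\]
Hence the densities in \eqref{swap} are uniformly integrable.

Take $x=0$ in \eqref{swap}, and restrict to the event that $y$ comes after $0$ on $\gamma$. Average over $y$, distributed as the difference of two independent uniform points of an $n\times n$ box. Let $f_n$ be the average of the indicator of this event. For bounded local $G$, the left side is $\ee[G(\Phi_0\omega)f_n]+o(1)$, since $\gamma$ eventually leaves any finite set for good. Taking weak limits in $L^1$ along a subsequence, we get
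\[
\ee[G(\Phi_0\omega)f]=\ee[G(\omega)\tilde f]
\]
with $\tilde f$ integrable.

It remains to check that $f>0$ on $\{0\in\gamma\}$. Let $\mathcal A\subseteq\{0\in\gamma\}$, and let $n_{\mathcal A}$ count the points of the box from which $\mathcal A$ is seen. These points are ordered along $\gamma$, so $\ee[f_n;\mathcal A]\ge n^{-4}\ee\binom{n_{\mathcal A}}2$. Hence $\ee[f;\mathcal A]\ge\pp(\mathcal A)^2/2$. Reversal before $\gamma_0$ is handled in the same way.
\end{proof}

\emph{Invariant functions are insensitive to such changes.} Suppose that $\omega$ and $\omega'$ have laws absolutely continuous with respect to $\pp_0$, and differ only in the values of $\xi$ on $\gamma$ after $\gamma_0$. Then every bounded $\mi$-measurable function takes the same value at both, almost surely. Indeed, approximate the function in $L^1$ by a local one, and average along $\gamma_{-1},\gamma_{-2},\ldots$. The window around $\gamma_{-t}$ meets the changed edges for only a vanishing fraction of $t$, so the two averages have the same limit.

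Between $\gamma_t$ and $\gamma_{t+1}$, the wall crosses one or two edges of $\zz^2$. Let $e_t$ be always the first of them, or always the last, the choice being made so that $\pp_0(\Delta_{e_0}\ne0)>0$. Let $Q$ be $\pp_0$ conditioned on the invariant event $\{\pp_0(\Delta_{e_0}\ne0\mid\mi)>0\}$. By the last paragraph, the image of $Q$ under $\Phi_0$ has a density $\rho$ with respect to $Q$, and $\ee_Q[\rho\mid\mi]=1$.

A \emph{scheme} is a sequence of laws of $(\omega,\bt)$, where $\bt=(t_1<\cdots<t_r)$ and $r$ is fixed, with the following properties.
\begin{enumerate}
\item[(S1)] The density with respect to $Q\times(\text{counting measure})$ depends only on $q$ and $\bt$. Auxiliary randomness is allowed, and is regarded as part of $\bt$.
\item[(S2)] The law of each $\theta^{t_i}\omega$ is at most a constant times $Q$.
\item[(S3)] The gaps $t_{i+1}-t_i$ tend to infinity in probability.
\end{enumerate}
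Events of vanishing probability will be ignored. Shifting a time by a fixed integer gives another scheme.

By (S1), the law of $(\Phi_{t_j}\omega,\bt)$ has density $\rho(\theta^{t_j}\omega)$ with respect to that of $(\omega,\bt)$. By (S2), these densities are uniformly integrable. So \emph{any bound or convergence in probability along a scheme remains true when $\omega$ is replaced by $\Phi_{t_j}\omega$.} We call this transfer. As a first application, along any scheme $s<z<t$,
\begin{equation}\label{local}
u_{e_z}(\Phi_s\Phi_t\omega)-u_{e_z}(\xi^\gamma)\to0\quad\text{in probability.}
\end{equation}
Indeed, the two configurations agree on any fixed window around $\gamma_z$ with probability tending to one. By transfer and Lemma \ref{flip}, $u$ can be approximated by the same local function at both.

For $s<t$, define the free energy $F(s,t):=-\log Z(\xi;\gamma_s,\gamma_t)$.

\begin{lem}\label{walk}
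The following hold along every scheme.
\begin{enumerate}
\item[(a)] For times $s<t$, $|F(s,t)|\to\infty$ in probability.
\item[(b)] For times $r<s<t$, $F(r,t)-F(r,s)-F(s,t)$ is tight.
\item[(c)] Let $X_i=F(t_i,t_{i+1})$. For each $\delta>0$ there is $M$ such that eventually, for all sign vectors $\varepsilon$ and all Borel sets $D$, which may depend on $\bt$,
\[
\pp(X\in D)\le\pp((\varepsilon_iX_i)_i\in D^M)+\delta,
\]
where $D^M$ is the $M$-neighborhood of $D$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Let $z=s+j$ with $j$ uniform in $[R,2R)$, where $R\to\infty$ so slowly that $s<z<t$ is a scheme. Obtain $\omega'$ by resampling $\xi_{e_z}$ from its conditional law given the rest of $\omega$. By \eqref{cavity} and symmetry, this conditional law is equivalent to the law of $J_e$. The resampling preserves the scheme and all invariant functions.

Write $e=e_z$ and $\eta=\tanh\beta(\xi_e'-\xi_e)$. From the definition of $Z$,
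\[
F(s,t)(\omega')-F(s,t)(\omega)=\log\frac{1+\eta\,u_e(\xi)}{1-\eta\,u_e(\Phi_s\Phi_t\omega)}.
\]
By \eqref{local}, this is $d+o(1)$ in probability, where $d$ is the same expression with $u_e(\xi^\gamma)$ in the denominator. Note that $d\ne0$ when $\eta\Delta_e\ne0$.

Write $\ee[e^{i\lambda d}\mid\omega,z]=\kappa(\theta^z\omega)$, and let $\bar\kappa=\ee_Q[\kappa\mid\mi]$. Average over $j$ and use the mean ergodic theorem and (S2). For bounded invariant $G$ we get
\[
\ee[Ge^{i\lambda F(s,t)}]=\ee[G\bar\kappa\,e^{i\lambda F(s,t)}]+o(1).
\]
By the choice of $Q$, the conditional law of $d$ given $\mi$ is almost surely not concentrated at $0$. So for Lebesgue almost every $\lambda$, we have $\bar\kappa\ne1$ almost surely. Taking $G$ to be truncations of $1/(1-\bar\kappa)$ gives $\ee e^{i\lambda F(s,t)}\to0$ for these $\lambda$. This implies (a).

(b) Given $\delta>0$, there is $R$ such that, with probability at least $1-\delta$, some $z\in[s,s+R)$ has $|\Delta_{e_z}|\ge1/R$. Apply \eqref{simon} at $e_z$, with $A$ the part of $\gamma$ between $\gamma_r$ and $\gamma_t$, and use \eqref{local}. This shows that $F(r,s)+F(s,t)-F(r,t)$ is bounded above in probability. By transfer, the same is true for $\Phi_r\Phi_s\omega$. By \eqref{zdef}, in that configuration the three free energies become
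\[
-F(r,s),\qquad F(r,t)-F(r,s),\qquad F(s,t)-F(r,s),
\]
so the combination changes sign. This proves (b).

(c) By iteration, it suffices to change the sign of one coordinate $X_j$. Let $a=t_j+l$ and $b=t_{j+1}+l'$, with $l$ and $l'$ independent and uniform in $[0,R)$. The law of $(\Phi_a\omega,\bt)$ has density $R^{-1}\sum_{l<R}\rho(\theta^{t_j+l}\omega)$. For large $R$ this is close to $1$ in $L^1$, uniformly along the scheme. The same holds for $\Phi_b$. So we can fix $R$ such that $\omega^*=\Phi_a\Phi_b\omega$ and $\omega$ have laws within $\delta/2$ in total variation, jointly with $\bt$.

Let $F^*$ and $X^*$ be computed from $\omega^*$. By \eqref{zdef}, $F^*(a,b)=-F(a,b)$, so $X_j^*+X_j$ is tight. For $i<j$, \eqref{zdef} and (b) give
\[
F^*(t_i,a)=F(t_i,b)-F(a,b)=F(t_i,a)+\text{a tight error}.
\]
Since (b) also holds for $\omega^*$, by transfer, it follows that $X_i^*-X_i$ is tight. The case $i>j$ is symmetric. This proves (c).
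\end{proof}

\subsection{Proof of Proposition \ref{unique}}
We estimate an entropy in two ways. Let $k$ be a large integer, to be fixed below, and let $L\to\infty$. Let $n$ be the largest integer with $k^n\le L^{1.8}$. Draw $\omega$ from $Q$, and tile the plane by $L\times L$ squares with a uniformly random offset. Cut the increasing list of times at which $\gamma$ visits a given tile into consecutive groups of size $k^n$, discarding the remainder. A tile contains a constant times $L^2$ visits on average, so time $0$ is discarded with vanishing probability. We condition on its being kept.

Let $t$ be uniform in the group of $0$, and let $t_0$ be a uniform visit to the tile of $0$. Define $h_s=F(t_0,s)$ for $s>t_0$, $h_s=-F(s,t_0)$ for $s<t_0$, and $h_{t_0}=0$. Let $\mathcal H$ be the mean Shannon entropy of $\lfloor h_t\rfloor$ given $\omega$, the tiling and $t_0$.

\emph{Upper bound.} Let $x$ and $y$ lie in a tile, and join them by a dual path $\pi$ of length $O(L)$. By \eqref{zdef}, $\log Z(\xi;x,y)$ is the difference between the values at $-J_\pi$ and $J_\pi$ of the function
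\[
J'\mapsto\log(\Gamma^1)^\pi\bigl(e^{\beta\sum_\pi J'_e\sigma_e}\bigr).
\]
This function is independent of $J_\pi$ and is $\beta$-Lipschitz in each coordinate. Symmetry and the Efron--Stein inequality give $\ee(\log Z(\xi;x,y))^2=O(L)$. This is the classical bound on interface free energies; see \cite{AW,ANSW}.

So the expected fraction of pairs in a tile with $|\log Z|>L^{0.6}$ tends to zero. By mass transport, the tile of $0$ contains fewer than $\delta L^2$ visits with probability $O(\delta)$. Hence $\pp(|h_t|>L^{0.6})\to0$. Since $t$ takes at most $L^2$ values,
\begin{equation}\label{upper}
\mathcal H\le(0.6+o(1))\log L.
\end{equation}

\emph{Lower bound.} Write the position of $t$ in its group in base $k$, starting with the most significant digit. By the chain rule, $\mathcal H$ is at least the sum, over the digits, of the mutual information between that digit and $\lfloor h_t\rfloor$ given the earlier digits. We claim that, apart from a bounded number of final digits, each term is at least $0.4\log k$ for large $L$. This gives $\mathcal H\ge(0.72-o(1))\log L$, which contradicts \eqref{upper}.

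To prove the claim, consider any sequence of values of $L$ and of digits for which the number of later digits tends to infinity. The earlier digits determine a block, made of $k$ consecutive sub-blocks. The current digit $\iota$ is the index of the sub-block that contains $t$.

Draw $m=99$ independent uniform times $s_{i,1}\le\cdots\le s_{i,m}$ from each sub-block $i$. Together with $t$, and also with $t_0$, these times form a scheme after sorting. Here (S2) holds by mass transport, because each time has a bounded density with respect to the uniform law on the group or on the visits to the tile. By Lemma \ref{walk}(b), the increments of $h$ between the sampled times equal the corresponding values of $F$ up to tight errors. So parts (a) and (c) of the lemma apply to them. Put
\[
Y_i:=h_{s_{i,1}},\qquad W_i:=\max_{a<m}|h_{s_{i,a+1}}-h_{s_{i,a}}|.
\]
The $W_i$ tend to infinity in probability, and they are independent of $\iota$.

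We try to guess $\iota$ from $\lfloor h_t\rfloor$ and the samples. Call $i$ a candidate if $|\lfloor h_t\rfloor-Y_i|\le mW_i+1$, and list the $\ell=\lceil k^{0.51}\rceil$ candidates with the smallest $W_i$. By exchangeability, $h_t$ lies between the extreme sampled heights of its own sub-block with probability at least $1-2/(m+1)=0.98$. In that case $\iota$ is a candidate. A candidate $\iota$ is on the list unless at least $\ell$ indices $i\ne\iota$ satisfy $|h_t-Y_i|\le mW_i+2$ and $W_i\le W_\iota$.

To bound the probability of this last event, apply Lemma \ref{walk}(c), giving independent random signs to the increments inside the sub-blocks other than $\iota$. This does not change any $W_i$. Up to an error $0.01+o(1)$, the probability is at most $\pp(U\ge\ell)$, where, after the sign changes,
\[
U:=\#\{i\ne\iota:\ |h_t-Y_i|\le2mW_i,\ W_\iota\ge W_i/2\}.
\]
Let $n(i,\iota)$ be the number of sub-blocks $j$ strictly between $i$ and $\iota$ with $W_j\ge W_i/2$. Then $h_t-Y_i$ contains at least $n(i,\iota)$ terms of size at least $W_i/2$ with independent signs. By the Littlewood--Offord bound of Erd\H os \cite{E}, it lies in a given interval of length $4mW_i$ with probability at most $Cm/\sqrt{1+n(i,\iota)}$, where $C$ is universal.

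For fixed $i$, as $\iota$ runs over the indices on one side of $i$ with $W_\iota\ge W_i/2$, the number $n(i,\iota)$ takes the values $0,1,2,\ldots$ in turn. Averaging over $\iota$, we get
\[
\ee U\le2Cm\sum_{j=1}^kj^{-1/2}\le4Cm\sqrt k.
\]
If $k$ is large enough, then $\pp(U\ge\ell)\le0.01$. So the list eventually misses $\iota$ with probability at most $0.05$. By Fano's inequality, the conditional entropy of $\iota$ given $\lfloor h_t\rfloor$ and the samples is at most
\[
\log2+\log\ell+0.05\log k\le0.6\log k.
\]
Given the block and the other conditioning, the samples are independent of $t$. Hence the mutual information is at least $0.4\log k$. This proves the claim, and completes the proofs of Proposition \ref{unique} and Theorem \ref{square}.

\end{document}
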